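\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=15cm]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\Id}{Id}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\G{\mathcal G}
\def\Op{\mathcal O}
\def\F{\mathcal F}
\def\B{\mathcal B}
\def\N{\mathcal N}
\def\U{\mathcal U}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}
\title{\textbf{Fragmentation of Hamiltonian homeomorphisms\\ of the ball in all dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
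\maketitle

\begin{abstract}
We prove the $C^0$ fragmentation lemma for the symplectic ball of any dimension. A compactly supported Hamiltonian diffeomorphism or homeomorphism that is uniformly close to the identity is a product of a fixed number of maps subordinate to a given cover, and the size of each factor is at most proportional to its own. To our knowledge this was known only on surfaces.

We then apply the lemma to the group of Hamiltonian homeomorphisms of the ball. Its commutator subgroup is simple and lies in every non-trivial normal subgroup. The whole group is either simple or has an uncountable abelianization, and the alternative is decided by a property of smooth maps. We also characterize the homogeneous quasimorphisms that are $C^0$ continuous.
\end{abstract}

\section{Introduction}

Cardin and Viterbo \cite{CV} showed that Poisson commutation survives uniform limits. Their theorem, like that of Eliashberg and Gromov, suggests that continuous Hamiltonians and symplectic homeomorphisms should obey a local calculus. The first tool such a calculus needs is a partition of unity, that is, a way of writing a map as a product of maps with small supports.

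In the smooth category one multiplies the Hamiltonian $H$ by a cut-off function $\chi$. No uniform estimate survives this. The new vector field contains the term $HX_\chi$, and a map very close to the identity may have a very large Hamiltonian. The factors therefore need not be close to the identity, and nothing passes to the limit.

The statement that a $C^0$ small map has $C^0$ small factors is known as $C^0$ \emph{fragmentation}. On surfaces, versions of it were proved by Le Roux \cite{LR}, by Entov, Polterovich and Py \cite{EPP}, by Seyfaddini \cite{Sey}, and with a linear bound by Serraille \cite{Ser}. It underlies much of what is known about area-preserving homeomorphisms. These proofs rely on planar topology. In higher dimension the closest result we know is due to Buhovsky, Humili\`ere and Seyfaddini \cite{BHS}, who circumvent the problem by working with $\varphi\times\varphi^{-1}$ on a product.

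We prove the lemma for balls of all dimensions, by an elementary method, and draw the consequences for the structure of the group.

Let $\C^n$ carry its standard symplectic form. For $U\subset\C^n$ open, $\Ham(U)$ denotes the group of time-one maps of smooth Hamiltonians with compact support in $U$. We write $\|g\|=\sup_z|g(z)-z|$, and $B(r)$ is the open ball of radius $r$ centred at $0$.

\begin{definition}
\begin{enumerate}
\item For $V$ open and bounded, $\G_V$ is the group of homeomorphisms of $\C^n$ that are uniform limits of elements of $\Ham(V)$. The group of \textbf{Hamiltonian homeomorphisms} of an open set $U$ is $G(U)=\bigcup_{V\Subset U}\G_V$.
\item A continuous function $H(t,z)$ \textbf{generates the isotopy $g_t$ in $V$} if there are smooth Hamiltonians $H^\nu$, with compact support in $V$, such that $H^\nu\to H$ and the flows of the $H^\nu$ tend to $g_t$, both uniformly in $(t,z)$.
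\item A set $\Omega\subset\C^n$ is \textbf{complete Reinhardt} if $z\in\Omega$ and $|w_j|\le|z_j|$ for all $j$ imply $w\in\Omega$.
\end{enumerate}
\end{definition}

Throughout the paper, $n\ge1$ is arbitrary and $\Omega$ is a non-empty open complete Reinhardt set. Balls, ellipsoids, polydiscs and $\C^n$ itself are examples. Our main result is the following.

\begin{theorem}\label{frag}
Let $V\Subset\Omega$ be open and let $\U$ be an open cover of $\Omega$. There are distinct sets $U_1,\dots,U_k\in\U$, constants $\varepsilon,C>0$ and continuous maps
$$\Phi_i:\{g\in\G_V\mid\|g\|<\varepsilon\}\longrightarrow G(U_i)$$
such that
$$g=\Phi_1(g)\cdots\Phi_k(g),\qquad \|\Phi_i(g)\|\le C\|g\|.$$
They have two further properties.
\begin{enumerate}
\item If $g\in\Ham(V)$, then $\Phi_i(g)\in\Ham(U_i)$.
\item Suppose that a continuous $H$ generates an isotopy $g_t$ in $V$, with $\|g_t\|<\varepsilon$. Then $\Phi_i(g_t)$ is generated in $U_i$ by a continuous $H_i$ with $\sup|H_i|\le C\sup|H|$.
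\end{enumerate}
\end{theorem}

The second property is a partition of unity for continuous Hamiltonians that possess a flow.

The next theorem concerns the higher-dimensional form of Fathi's question \cite{Fathi}: is the group of Hamiltonian homeomorphisms of the ball simple? Consider the following property, in which only smooth maps appear.

\medskip
\noindent$(P_n)$\quad \emph{There are $m$ and $R\ge1$ such that every element of $\Ham(B(1))$ is a product of at most $m$ conjugates, in $\Ham(B(R))$, of elements of $\Ham(B(1/2))$.}
\medskip

\begin{theorem}\label{structure}
Let $G=G(\Omega)$ and $G'=[G,G]$.
\begin{enumerate}
\item[(a)] For every open cover $\U$ of $\Omega$, the subgroups $G(U)$, $U\in\U$, generate $G$.
\item[(b)] Every non-trivial subgroup of $G$ normalized by $G'$ contains $G'$. In particular $G'$ is simple, and the non-trivial normal subgroups of $G$ are exactly the subgroups containing $G'$.
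\item[(c)] If $(P_n)$ holds, then $G$ is simple. If $(P_n)$ fails, then $G/G'$ is uncountable. In particular, whether $G$ is simple depends only on $n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{hameo}
Every commutator in $G(\Omega)$ is the time-one map of an isotopy generated by a continuous Hamiltonian.
\end{corollary}

Recall that a homogeneous quasimorphism is a real function $q$ on a group such that $q(g^p)=p\,q(g)$ for $p\in\Z$ and $D=\sup|q(gh)-q(g)-q(h)|$ is finite.

\begin{theorem}\label{qm}
For a homogeneous quasimorphism $q$ on $\Ham(\Omega)$, the following are equivalent.
\begin{enumerate}
\item[(i)] $q$ vanishes on $\Ham(b)$ for some ball $b\subset\Omega$.
\item[(ii)] $q$ is $C^0$ continuous on $\Ham(V)$ for every $V\Subset\Omega$.
\item[(iii)] $q$ extends to a homogeneous quasimorphism on $G(\Omega)$ that is continuous on every $\G_V$, $V\Subset\Omega$.
\end{enumerate}
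\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The linear bound in theorem \ref{frag} is of optimal order, since $\|g\|\le\sum_i\|\Phi_i(g)\|$.
\item For $n=1$, the equivalence between simplicity and a smooth fragmentation property is due to Le Roux \cite{LR}, and the continuity criterion of theorem \ref{qm} to Entov, Polterovich and Py \cite{EPP}. In that dimension $G$ is not simple, by Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CGHS}.
\item We do \emph{not} decide $(P_n)$ for $n\ge2$, so the simplicity question itself is not settled here.
\item The proof uses the fact that $\Omega$ can be wound up inside a small ball. On a closed manifold it therefore applies only to maps supported in an embedded domain of this type.
\end{enumerate}
\end{remarks}

\subsection{Organization of the paper}

Section 2 collects what we need about smooth maps and Reinhardt sets.

Section 3 proves theorem \ref{frag}, without ever cutting off a Hamiltonian of $g$. If $T$ is a fixed smooth map supported in a small ball and $g$ is small, then the commutator $[T,g]=TgT^{-1}g^{-1}$ is small and is supported near that ball. Hence, modulo small factors with small supports, $g$ may be replaced by any smooth conjugate.

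Conjugation cannot reduce the volume of a support, so a second move is needed. We lift $g$ to the infinite cyclic cover of the complement of a complex hyperplane, stretch it there, and wind it back down by composing all its translates. This costs only small factors with small supports, and it makes the support as thin as we please in one complex direction. After $n$ such steps the support is a small polydisc.

Section 4 proves theorem \ref{structure} and its corollary, and section 5 proves theorem \ref{qm}. Appendix A contains the proof of a planar lemma. Appendix B records where the ideas come from.

\section{Preliminary material}

\subsection{Hamiltonian homeomorphisms}

The homeomorphisms of $\C^n$ supported in a given compact set form a completely metrizable topological group for uniform convergence. For $V$ bounded, $\G_V$ is a closed subgroup of such a group. We have $\|gh\|\le\|g\|+\|h\|$ and $\|g^{-1}\|=\|g\|$. If $T$ is a compactly supported diffeomorphism, then $\|TgT^{-1}\|\le \mathrm{Lip}(T)\|g\|$.

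For $g\in G(\Omega)$ and $U\subset\Omega$ open,
\begin{equation}\label{conj}
g\,G(U)\,g^{-1}=G(g(U)).
\end{equation}
Indeed, let $W\Subset U$, and let $u_\nu\in\Ham(W)$ and $g_\nu\in\Ham(\Omega)$ tend to $u$ and $g$. Then $g_\nu u_\nu g_\nu^{-1}\in\Ham(g_\nu(W))$, and for large $\nu$ the sets $g_\nu(W)$ lie in a fixed relatively compact open subset of $g(U)$. This gives one inclusion, and the other follows on replacing $g$ by $g^{-1}$.

If $F$ and $H$ generate $f_t$ and $h_t$, and $T$ is symplectic, then
\begin{equation}\label{formulas}
F_t+H_t\circ f_t^{-1},\qquad -F_t\circ f_t,\qquad F_t\circ T^{-1}
\end{equation}
generate $f_th_t$, $f_t^{-1}$ and $Tf_tT^{-1}$ respectively.

\subsection{Smooth maps}

We use two theorems of Banyaga \cite{Ban}.

\begin{enumerate}
\item[(B1)] If an open set $Y\subset\R^{2n}$ is covered by open sets $U\subset Y$, then the groups $\Ham(U)$ generate $\Ham(Y)$.
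\item[(B2)] The kernel of the Calabi homomorphism $\Cal:\Ham(\Omega)\to\R$ is perfect.
\end{enumerate}

The Calabi homomorphism maps $\Ham(b)$ onto $\R$ for every ball $b$, however small. Hence every element of $G(\Omega)$ is a uniform limit of elements of $\ker\Cal$.

We also use the ordinary cut-off, but only for \emph{fixed} smooth isotopies. If a Hamiltonian isotopy keeps a compact set $K$ inside an open set $Y$, then its end point agrees near $K$ with an element of $\Ham(Y)$.

\subsection{Reinhardt sets}

A complete Reinhardt set is star-shaped about $0$. Every compact subset of $\Omega$ lies in a compact complete Reinhardt subset of $\Omega$, namely the smallest complete Reinhardt set containing it. Every $V\Subset\Omega$ lies in an open complete Reinhardt set $V'\Subset\Omega$. \emph{In theorem \ref{frag} we may therefore assume that $V$ is complete Reinhardt}, and we do so.

\begin{lemma}\label{alex}
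Every $\varphi\in\Ham(V)$ is the time-one map of a smooth Hamiltonian with compact support in $V$ whose flow satisfies $\|\varphi_t\|\le\|\varphi\|$ for all $t$.
\end{lemma}

\begin{proof}
This is Alexander's trick. Assume $\varphi\ne\Id$ and set $\varphi^s(z)=s\varphi(z/s)$. Then $\varphi^s\in\Ham(sV)$ and $\|\varphi^s\|=s\|\varphi\|$. Choose $s_0>0$ such that $s_0V$ has diameter at most $\|\varphi\|$. Join $\Id$ to $\varphi^{s_0}$ by any Hamiltonian isotopy with compact support in $s_0V$, and continue along $\varphi^s$, $s_0\le s\le1$.

The second part is a smooth symplectic isotopy supported in a compact star-shaped subset of $V$. The complement of that subset is connected, so the isotopy has a Hamiltonian with the same support.
\end{proof}

\begin{lemma}\label{slit}
Let $a,\eta>0$. There is a Hamiltonian isotopy $\sigma_t$ of $\C$, $0\le t\le1$, such that $|\sigma_t(z)|\le|z|+\eta$ for all $t$ and $z$, and such that $\sigma_1(\{|z|\le a\})$ does not meet the half-line $[0,+\infty)$.
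\end{lemma}

The proof is given in appendix A.

\section{Rolling up and the proof of theorem \ref{frag}}

\subsection{Operations}

We shall build the factors of $g$ by explicit formulas. It is convenient to record once what these formulas have in common. Fix $V$ and set $\N_\varepsilon=\{g\in\G_V\mid\|g\|<\varepsilon\}$.

\begin{definition}
Let $Y\subset\R^{2n}$ be open. An \textbf{operation on $Y$} is a map $\Phi$ from some $\N_\varepsilon$ to the homeomorphisms of $\R^{2n}$, for which there are a constant $C$ and a compact set $K\subset Y$, called a \textbf{carrier}, with the following properties.
\begin{enumerate}
\item[(O1)] $\Phi$ is continuous, $\supp\Phi(g)\subset K$ and $\|\Phi(g)\|\le C\|g\|$.
\item[(O2)] Let $H$ be smooth with compact support in $V$, and suppose that its flow $g_t$ stays in $\N_\varepsilon$. Then $\Phi(g_t)$ is the flow of a smooth Hamiltonian $\Phi_*H$ supported in $K$, and $\sup|\Phi_*H|\le C\sup|H|$.
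\item[(O3)] If such Hamiltonians $H^\nu$ converge uniformly, and their flows converge uniformly to an isotopy in $\N_\varepsilon$, then the $\Phi_*H^\nu$ converge uniformly.
\end{enumerate}
Two operations are identified when they agree on some $\N_\varepsilon$.
\end{definition}

By (\ref{formulas}), the operations on $Y$ form a group $\Op(Y)$ under the pointwise product $(\Phi\Psi)(g)=\Phi(g)\circ\Psi(g)$. If $T\in\Ham(Y)$ and $\Phi$ has carrier $K$, then $T\Phi T^{-1}$ is an operation with carrier $T(K)$. The tautological map $\iota(g)=g$ is an operation on $\Omega$ with carrier $\overline V$.

We shall often use the following observation. \emph{If $\Phi$ is an operation on $Y$, and for all small $g$ the map $\Phi(g)$ is supported in a closed ball contained in $Y$, then this ball is a carrier.} Indeed, $\Phi_*H$ is then locally constant in $z$ on the complement of the ball. This complement is connected, and $\Phi_*H$ vanishes at infinity.

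For an open ball $b\subset Y$, let $\Op_b\subset\Op(Y)$ be the subgroup of operations having a carrier inside $b$. For a family $\B$ of open balls in $Y$ that covers $Y$, let $\F(Y,\B)$ be the subgroup generated by the $\Op_b$, $b\in\B$.

\begin{lemma}\label{commutator}
\begin{enumerate}
\item Each $\Op_b$ is a normal subgroup of $\Op(Y)$. Hence so is $\F(Y,\B)$.
\item If $\Phi\in\Op(Y)$ and $T\in\Ham(Y)$, then $T\Phi T^{-1}\equiv\Phi$ modulo $\F(Y,\B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi$ have a carrier $K\subset b$. The support of $(\Phi\Psi\Phi^{-1})(g)$ lies in $\Phi(g)(K)$, hence within distance $C\|g\|$ of $K$. For small $g$ it is therefore contained in a fixed closed ball inside $b$. This proves the first statement.

For the second, (B1) and induction reduce us to the case $T\in\Ham(b)$ with $b\in\B$. The product $(T\Phi T^{-1})\Phi^{-1}$ is an operation. Its value at $g$ can also be written
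$$T\circ\big(\Phi(g)\,T^{-1}\,\Phi(g)^{-1}\big),$$
so it is supported in $\supp T\cup\Phi(g)(\supp T)$. For small $g$ this set again lies in a fixed closed ball inside $b$.
\end{proof}

From now on, $\B$ is the family of all open balls contained in some member of $\U$, and $\F=\F(\Omega,\B)$. Our aim is to prove that $\iota\in\F$.

\subsection{The rolling-up map}

Write $z=(z_1,z')$ and consider the covering map
$$p:(0,\infty)\times\R\times\C^{n-1}\longrightarrow(\C\setminus\{0\})\times\C^{n-1},\qquad p(I,\theta,z')=\big(\sqrt{I/\pi}\,e^{2\pi i\theta},\,z'\big).$$
It pulls $dx_1\wedge dy_1$ back to $dI\wedge d\theta$. Hence $\widetilde\Omega=p^{-1}(\Omega)$ is an open subset of a standard symplectic $\R^{2n}$, on which we use the Euclidean distance of the coordinates $(I,\theta,z')$. The deck group is generated by $\tau:\theta\mapsto\theta+1$.

Let $K\subset\widetilde\Omega$ be compact, choose an integer $A$ with $K\subset\{|\theta|\le A\}$, and put $N=2A+3$. Let $h$ be a homeomorphism supported in $K$ with $\|h\|\le1/N$, and let $h_k=\tau^kh\tau^{-k}$. We make the following claim.

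\medskip
\noindent$(*)$\quad \emph{Let $w$ be a point with angular coordinate $\theta_0$, and apply to it successively $h_a,h_{a+1},\dots,h_b$. Then only the factors with $|k-\theta_0|\le A+1$ can move the point, and the point stays within distance $N\|h\|$ of $w$.}
\medskip

Indeed, as long as the point is within distance $1$ of $w$, a factor that moves it must satisfy $|k-\theta_0|\le A+1$. There are at most $N$ such integers $k$, and each factor moves the point by at most $\|h\|$. By induction the point never gets farther than $N\|h\|\le1$ from $w$. The same argument applies to the inverses, taken in the opposite order.

It follows that the ordered product
$$\widetilde R(h)=\cdots\circ h_1\circ h_0\circ h_{-1}\circ\cdots$$
is locally a finite product, and that it is a homeomorphism. It commutes with $\tau$, it is supported in $\bigcup_k\tau^kK$, and $\|\widetilde R(h)\|\le N\|h\|$. It therefore descends to a homeomorphism supported in $p(K)$. We extend the latter by the identity to $\C^n$ and call it $R(h)$. It does not depend on the choice of $K$ or $A$.

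Let $\widetilde\B$ be the family of open balls $\tilde b\subset\widetilde\Omega$ such that $p(\tilde b)$ lies in a ball of $\B$. This family covers $\widetilde\Omega$. Put $\widetilde\F=\F(\widetilde\Omega,\widetilde\B)$.

\begin{lemma}\label{roll}
Let $\Phi$ be an operation on $\widetilde\Omega$ with carrier $K$.
\begin{enumerate}
\item The map $R\Phi:g\mapsto R(\Phi(g))$ is an operation on $\Omega$ with carrier $p(K)$.
\item If $\Psi\in\widetilde\F$, then $R(\Psi\Phi)\equiv R\Phi$ modulo $\F$.
\end{enumerate}
\end{lemma}

The map $R$ is not a homomorphism, and we do not need it to be one.

\begin{proof}
Continuity follows from local finiteness. On $K$ the coordinate $I$ ranges in a compact interval of $(0,\infty)$, and $p$ is Lipschitz on the corresponding slab. Hence $\|R(h)\|\le\mathrm{const}\cdot\|h\|$, and (O1) holds.

Suppose that $h^t$ is generated by $H$, supported in $K$. By (\ref{formulas}), the isotopy $\widetilde R(h^t)$ is generated by
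$$\sum_{k\in\Z}H_t\circ\tau^{-k}\circ\big(\cdots\circ h^t_{k+2}\circ h^t_{k+1}\big)^{-1}.$$
By $(*)$, the term of index $k$ vanishes at points whose distance from $\tau^kK$ exceeds $1$. So at each point at most $N$ terms are non-zero. The sum is smooth and $\tau$-invariant. It is supported in $\bigcup_k\tau^kK$, because every $h^t_k$ preserves this set. It therefore descends to a Hamiltonian supported in $p(K)$ and bounded by $N\sup|H|$. This gives (O2), and the same formula gives (O3).

For the second statement, induction reduces us to the case where $\Psi$ has a carrier $K'$ in a ball $\tilde b\in\widetilde\B$. Let $b\in\B$ contain $p(\tilde b)$, and write $h=\Phi(g)$ and $c=\Psi(g)$.

Let $w$ be at distance more than $N\|h\|$ from $\bigcup_k\tau^kK'$. By $(*)$, the successive images of $w$ in the product $\widetilde R(h)$ never meet the support of any $c_k$. Inserting the factors $c_k$ therefore changes nothing, and $\widetilde R(ch)(w)=\widetilde R(h)(w)$.

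Consequently $R(h)^{-1}R(ch)$ is supported in the image under $p$ of the closed $N\|h\|$-neighbourhood of $K'$. For small $g$, this image lies in a fixed closed ball inside $b$. By the first statement, $(R\Phi)^{-1}R(\Psi\Phi)$ is an operation, so it belongs to $\Op_b$.
\end{proof}

\subsection{Shrinking the carrier}

\begin{proposition}\label{shrink}
Let $\Phi\in\Op(\Omega)$ have a complete Reinhardt carrier $K$, and let $1\le j\le n$ and $r>0$. Then $\Phi$ is congruent modulo $\F$ to an operation with a complete Reinhardt carrier $K'$ satisfying
$$\max_{K'}|z_j|\le r,\qquad \max_{K'}|z_l|\le\max_K|z_l|\quad(l\ne j).$$
\end{proposition}

\begin{proof}
We may take $j=1$.

\emph{Step 1: moving off the slit.} Let $a>0$ bound $|z_1|$ on $K$, let $\eta>0$ be smaller than the distance from $K$ to the complement of $\Omega$, and take $\sigma_t$ from lemma \ref{slit}. If $(z_1,z')\in K$, then $(|z_1|,z')\in K$, and so $(|z_1|+\eta,z')\in\Omega$. Since $\Omega$ is complete Reinhardt, $(\sigma_t(z_1),z')\in\Omega$ for all $t$.

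Hence there is $T\in\Ham(\Omega)$ that agrees with $\sigma_1\times\Id$ on $K$. By lemma \ref{commutator}, $\Phi\equiv\Phi_1:=T\Phi T^{-1}$ modulo $\F$. The carrier $T(K)$ of $\Phi_1$ does not meet the set $\{z_1\in[0,+\infty)\}$.

\emph{Step 2: lifting.} The map $p$ restricts to a symplectomorphism
$$p_0:\widetilde\Omega\cap\{0<\theta<1\}\longrightarrow\Omega\setminus\{z_1\in[0,+\infty)\}.$$
Its inverse is smooth, hence Lipschitz on $T(K)$. So $\widetilde\Phi=p_0^{-1}\Phi_1p_0$, extended by the identity, is an operation on $\widetilde\Omega$ with carrier $\widetilde K=p_0^{-1}(T(K))$. The translates of $\widetilde K$ are pairwise disjoint, and therefore $R\widetilde\Phi=\Phi_1$.

\emph{Step 3: stretching.} The maps
$$S_s(I,\theta,z')=(I/s,\ s\theta,\ z'),\qquad 1\le s\le\Lambda,$$
form a Hamiltonian isotopy. They send $\widetilde\Omega$ into itself, because $\Omega$ is complete Reinhardt. So there is $S\in\Ham(\widetilde\Omega)$ that agrees with $S_\Lambda$ on $\widetilde K$. By lemma \ref{commutator} applied on $\widetilde\Omega$, we have $S\widetilde\Phi S^{-1}=\Psi\widetilde\Phi$ for some $\Psi\in\widetilde\F$. Lemma \ref{roll} now gives
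$$R(S\widetilde\Phi S^{-1})\equiv R\widetilde\Phi=\Phi_1\equiv\Phi\pmod{\F}.$$

The left-hand side has carrier $p(S_\Lambda\widetilde K)$, a compact subset of $\Omega$. On this set $|z_1|\le(a+\eta)/\sqrt\Lambda$, and its projection to $z'$ is that of $K$. Take $\Lambda$ large, and let $K'$ be the smallest complete Reinhardt set containing this carrier.
\end{proof}

\begin{proof}[Proof of theorem \ref{frag}]
Choose $r$ so small that the polydisc $\{|z_j|\le r,\ 1\le j\le n\}$ lies in a ball of $\B$. Start from $\iota$ and apply proposition \ref{shrink} for $j=1,\dots,n$ in turn. We find that $\iota$ is congruent modulo $\F$ to an operation carried by this polydisc. Hence $\iota\in\F$.

For $U\in\U$, the groups $\Op_b$ with $b\subset U$ generate a normal subgroup of $\Op(\Omega)$. These normal subgroups together generate $\F$. We may therefore collect terms and write
$$\iota=\Phi_1\cdots\Phi_k,$$
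where $\Phi_i$ has a carrier $K_i\subset U_i$ and the sets $U_i\in\U$ are distinct. For $\varepsilon$ small, this identity holds on all of $\N_\varepsilon$. Continuity and the bound $\|\Phi_i(g)\|\le C\|g\|$ come from (O1).

Choose open sets $W_i$ with $K_i\subset W_i\Subset U_i$. If $g\in\Ham(V)$ and $\|g\|<\varepsilon$, then lemma \ref{alex} and (O2) show that $\Phi_i(g)\in\Ham(W_i)$. Such $g$ are dense in $\N_\varepsilon$, so by continuity $\Phi_i(\N_\varepsilon)\subset\G_{W_i}\subset G(U_i)$.

Finally, let $H^\nu$ be smooth Hamiltonians approximating a continuous $H$ as in the last assertion. For large $\nu$ their flows stay in $\N_\varepsilon$. By (O2) and (O3), the uniform limit of the $(\Phi_i)_*H^\nu$ is the required $H_i$.
\end{proof}

\section{Normal subgroups and the proof of theorem \ref{structure}}

\subsection{Generation and the commutator subgroup}

\begin{proof}[Proof of (a)]
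Let $g\in\G_V$ with $V\Subset\Omega$. Write $g=\varphi h$, where $\varphi\in\Ham(V)$ and $\|h\|$ is smaller than the constant $\varepsilon$ of theorem \ref{frag}. Apply (B1) to $\varphi$ and theorem \ref{frag} to $h$.
\end{proof}

\begin{proof}[Proof of (b)]
Let $E$ be a non-trivial subgroup of $G$ normalized by $G'$. Call an open set $W\subset\Omega$ \emph{good} if $[G(W),G(W)]\subset E$. Open subsets of good sets are good.

\emph{Some ball is good.} Choose $f\in E$ and a ball $b_0\subset\Omega$ with $f(b_0)\cap b_0=\emptyset$. Let $u,v\in G(b_0)\cap G'$. Then $[u,f]\in E$. This element is the product of $u$ and a map supported in $f(b_0)$, so
$$[u,v]=[[u,f],v]\in E.$$
Now choose a ball $b\subset b_0$ and maps $T_1,T_2\in\Ham(b_0)$ such that $b$, $T_1(b)$ and $T_2(b)$ are pairwise disjoint. For $u,v\in G(b)$, the elements $u'=[u,T_1]$ and $v'=[v,T_2]$ lie in $G(b_0)\cap G'$, and $[u',v']=[u,v]$. Hence $b$ is good.

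\emph{If $W$ is good and $g\in G$, then $g(W)$ is good.} For $g\in G'$ this follows from (\ref{conj}). In general, any two elements of $G(g(W))$ lie in $G(g(W_0))$ for some $W_0\Subset W$. Choose $\varphi\in\ker\Cal$ so close to $g$ that $g(W_0)\subset\varphi(W)$. By (B2) we have $\varphi\in G'$. So $\varphi(W)$ is good, and therefore so is $g(W_0)$.

It follows that the subgroup $E_0\subset E$ generated by the groups $[G(W),G(W)]$, with $W$ good, is normal in $G$. Since $\Ham(\Omega)$ acts transitively on $\Omega$, the good sets cover $\Omega$. By paracompactness there is an open cover $\U$ such that the union of any two intersecting members is good.

By (a), the groups $G(U)$, $U\in\U$, generate $G$. Any two of these generators either have disjoint supports or lie in a common $G(W)$ with $W$ good. In both cases they commute modulo $E_0$. Hence $G/E_0$ is abelian, and $G'\subset E_0\subset E$.
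\end{proof}

\begin{proof}[Proof of corollary \ref{hameo}]
By (\ref{formulas}), the time-one maps of isotopies generated by continuous Hamiltonians in sets $V\Subset\Omega$ form a subgroup of $G$. This is the group of Oh and M\"uller \cite{OM}. It is normal: if $H^\nu\to H$ and $g_\nu\to g$, then $H^\nu\circ g_\nu^{-1}\to H\circ g^{-1}$ uniformly, and the conjugated flows converge as well. It is non-trivial, so it contains $G'$ by (b).
\end{proof}

\subsection{The dichotomy}

Conjugation by translations and dilations preserves the class of Hamiltonian diffeomorphisms, and so also that of Hamiltonian homeomorphisms. We use this freely.

\begin{proposition}\label{Pimplies}
If $(P_n)$ holds, then $G(\Omega)$ is simple.
\end{proposition}

\begin{proof}
We may assume $R\ge3$. Apply theorem \ref{frag} to $B(1)\Subset B(2)$, with a cover of $B(2)$ by balls of radius at most $1/2$. Each of these balls is sent into $B(1/2)$ by an element of $\Ham(B(R))$.

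Every $g\in G(B(1))$ is the product of an element of $\Ham(B(1))$ and an arbitrarily small element of $\G_{B(1)}$. Apply $(P_n)$ to the first factor and theorem \ref{frag} to the second. We obtain a number $m'$, independent of $g$, such that $g$ is a product of $m'$ conjugates, in $G(B(R))$, of elements of $G(B(1/2))$. Since $TfT^{-1}=[T,f]f$, and conjugates of commutators are commutators, we get
\begin{equation}\label{halving}
g=(\text{a product of $m'$ commutators in }G(B(R)))\cdot g^*,\qquad g^*\in G(B(1/2)).
\end{equation}

Let $A=4R$ and fix a unit vector $e$. For $k\ge0$, let $B_k$ be the ball of radius $2^{-k}$ centred at $A2^{-k}e$, and let
$$\Sigma_k=\{A2^{-k-2}<|z|<A2^{-k+1}\}.$$
The balls $B_k$ are pairwise disjoint, and $\Sigma_k\cap\Sigma_l=\emptyset$ when $|k-l|\ge3$. The shell $\Sigma_k$ contains the ball concentric with $B_k$ and $R$ times as large. It also contains the convex hull of $B_{k+1}$ and of the ball concentric with $B_k$ and half as large.

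Let $g_0\in G(B_0)$. Given $g_k\in G(B_k)$, apply (\ref{halving}) at the scale of $B_k$, and then conjugate $g^*$ into $B_{k+1}$ by a cut-off translation. This produces $g_{k+1}\in G(B_{k+1})$ such that
$$C_k=g_kg_{k+1}^{-1}$$
is a product of $m'+1$ commutators in $G(\Sigma_k)$.

Let $u_k\in G(\Sigma_k)$, where $k$ runs through a residue class modulo $3$. The supports are disjoint and shrink to the origin. Hence $\prod u_k$ is a homeomorphism, is the uniform limit of its partial products, and belongs to $\G_{B(2A)}$. Consequently, for $j=0,1,2$, the map
$$D_j=\prod_{i\ge0}C_{j+3i}$$
is a product of $m'+1$ commutators in $G(B(3A))$.

Put $P_j=\prod_{i\ge0}g_{j+3i}$. The $g_k$ commute with one another, so $D_j=P_jP_{j+1}^{-1}$ and
$$D_0D_1D_2=P_0P_3^{-1}=g_0.$$

After a translation and a dilation, we have proved the following. For every ball $b$, the group $G(b)$ lies in the commutator subgroup of $G(b^+)$, where $b^+$ is the concentric ball $4A$ times as large. The balls $b$ with $b^+\subset\Omega$ cover $\Omega$. So $G=G'$ by (a), and $G$ is simple by (b).
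\end{proof}

\begin{proposition}\label{countable}
If $G/G'$ is countable, then $(P_n)$ holds.
\end{proposition}

\begin{proof}
After a dilation we may assume $B(1)\Subset\Omega$. Let $B(1)\subset V_1\subset V_2\subset\cdots$ exhaust $\Omega$ by relatively compact open sets. Fix $f\ne\Id$ in $\Ham(B(1))$ with $\Cal(f)=0$. By (B2) and (b), the normal closure of $f$ in $G$ is $G'$.

Let $A_l$ be the set of products of at most $l$ conjugates of $f^{\pm1}$ by elements of $\G_{V_l}$, and let $\overline{A_l}$ be its closure in $\G_{V_l}$. Then $G'=\bigcup_lA_l$. By hypothesis, the completely metrizable group $\G_{B(1)}$ is covered by countably many closed sets of the form $\G_{B(1)}\cap g\overline{A_l}$. By Baire's theorem, one of them has non-empty interior. Since $\overline{A_l}^{\,-1}\,\overline{A_l}\subset\overline{A_{2l}}$, the set $\overline{A_{2l}}$ contains a neighbourhood of the identity in $\G_{B(1)}$. In particular, it contains $\Ham(B(r))$ for some $r\in(0,1)$.

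Let $\varphi\in\Ham(B(r))$. Approximate $\varphi$ by an element of $A_{2l}$, and approximate the conjugating maps by smooth ones. We obtain $\varphi=\varphi'h$. Here $\varphi'$ is a product of at most $2l$ conjugates of $f^{\pm1}$ in $\Ham(V_{2l})$, and $h\in\Ham(V_{2l})$ has norm as small as we like.

Cover $\Omega$ by balls of radius at most $r/2$. By theorem \ref{frag}, $h$ is a product of $k$ elements of the groups $\Ham(b)$, where $k$ and the balls $b$ do not depend on $\varphi$. By (B1), $f$ is a product of a fixed number of such elements. Only finitely many balls occur. For $R_0$ large, $V_{2l}\subset B(R_0)$, and each of these balls is sent into $B(r/2)$ by an element of $\Ham(B(R_0))$.

Thus every $\varphi\in\Ham(B(r))$ is a product of boundedly many conjugates, in $\Ham(B(R_0))$, of elements of $\Ham(B(r/2))$. Dilating by $1/r$ gives $(P_n)$.
\end{proof}

Propositions \ref{Pimplies} and \ref{countable} together prove (c).

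\section{Proof of theorem \ref{qm}}

Clearly (iii) implies (ii). If (ii) holds, then $|q|\le1$ on $\Ham(b)$ for a sufficiently small ball $b$. By homogeneity $q$ vanishes there, which is (i).

Assume (i). A homogeneous quasimorphism is invariant under conjugation, and $\Ham(\Omega)$ acts transitively on $\Omega$. Hence $q$ vanishes on $\Ham(U)$ for every member $U$ of some open cover of $\Omega$. Fix $V\Subset\Omega$. Theorem \ref{frag} gives $\varepsilon$ and $k$ such that
$$|q(\varphi)|\le kD\qquad\text{for all }\varphi\in\Ham(V)\text{ with }\|\varphi\|<\varepsilon.$$

Let $\varphi_\nu\in\Ham(V)$ converge to $g\in\G_V$, and fix an integer $p\ge1$. Since $\G_V$ is a topological group, $\|\varphi_\nu^p\varphi_\mu^{-p}\|<\varepsilon$ for all large $\nu$ and $\mu$. For these indices,
$$p\,|q(\varphi_\nu)-q(\varphi_\mu)|\le|q(\varphi_\nu^p\varphi_\mu^{-p})|+D\le(k+1)D.$$
As $p$ is arbitrary, $q(\varphi_\nu)$ converges. Interlacing two sequences shows that the limit depends only on $g$.

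This defines a continuous extension of $q$ to $\G_V$, and the extensions for different $V$ are compatible. Homogeneity and the bound $D$ on the defect pass to the limit. This proves (iii). \qed

\appendix

\section{Appendix: Proof of lemma \ref{slit}}

We use the coordinates $I=\pi|z|^2$ and $\theta=\arg z/2\pi\in\R/\Z$, and put $\rho=\eta/2$. Let $\chi(I)$ be a smooth function with values in $[0,1]$, vanishing near $0$ and equal to $1$ for $I\ge\pi\rho^2$. Let $h$ be a smooth function on $\R/\Z$ with
$$h(0)=0,\qquad h'(0)>\pi a^2,\qquad h'\ge-\pi\rho^2.$$
Such a function rises steeply on a short interval around $0$ and falls slowly elsewhere.

The equations
$$\dot I=-\chi(I)h'(\theta),\qquad\dot\theta=\chi'(I)h(\theta)$$
define a complete Hamiltonian flow $\psi_t$ of $\C$, equal to the identity near $0$. Since $\dot I\le\pi\rho^2$, we have $|\psi_t(z)|\le|z|+\rho$ for $0\le t\le1$.

The half-line $\theta=0$ is invariant. On its part $I\ge\pi\rho^2$, the backward flow increases $I$ at the constant rate $h'(0)$. Hence $\psi_1^{-1}([\rho,+\infty))$ lies outside the disc $\{|z|\le a\}$, which means that the image of this disc under $\psi_1$ misses $[\rho,+\infty)$. The isotopy $\sigma_t(z)=\psi_t(z)-t\rho$ has the required properties. \qed

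\section{Appendix: A short account of the ideas used}

Fragmentation of small homeomorphisms goes back to Edwards and Kirby \cite{EK}, and in the measure-preserving case to Fathi \cite{Fathi}. Their arguments use topological flexibility that has no evident symplectic counterpart in dimension at least four.

The ordered product of translates is the rolling-up construction of Mather \cite{Mather}, who introduced it to study commutators of $C^r$ diffeomorphisms. Commutators with a fixed smooth map are used to localize $C^0$ small symplectic maps in \cite{BHS}. Planar maps that nearly preserve $|z|$, as in lemma \ref{slit}, are familiar from Schlenk's book \cite{Schlenk}. What we add is the combination of these devices on the cyclic cover of the complement of a hyperplane. There, rolling up is symplectic, commutes with conjugation up to local terms, and reduces the volume of the support.

Once theorem \ref{frag} is available, the deductions follow known models. Part (b) of theorem \ref{structure} is the argument of Higman and Epstein \cite{Ep}. The infinite product in proposition \ref{Pimplies} is the one used by Fathi \cite{Fathi} and Le Roux \cite{LR}. In section 5, the passage from local boundedness to continuity is an observation of Shtern, used in the same way in \cite{EPP}.

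\end{document}
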